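\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bGa}{\boldsymbol{\Gamma}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Forcing higher-order uniformity with few linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The linear forms conditions behind the Green--Tao theorem involve exponentially many forms, because uniformity of order $s$ is certified by counting cubes with $2^s$ vertices. We show that much smaller configurations suffice. For every $s$, there is one translation-invariant configuration with $\exp(O(\log^3 s))$ points whose count controls the Gowers $U^s$-norm of every bounded function on $\ZZ_N$, $N$ prime. For hypergraphs and in characteristic two, $2^s$ points are necessary.

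For unbounded measures, we show that a linear forms condition with $\exp(O(\sqrt d\log d))$ forms implies orthogonality to all nilsequences of degree $d$, and hence a dense model theorem. We also show that, for a measure which has a pseudorandom majorant, the entire linear forms condition of Conlon, Fox and Zhao follows from a single count with quasi-polynomially many forms.
\end{abstract}

\maketitle

\section{Introduction}

Green and Tao~\cite{GT08} found long arithmetic progressions in the primes by showing that Szemer\'edi's theorem~\cite{Sze75} survives inside any sufficiently pseudorandom sparse set. Conlon, Fox and Zhao~\cite{CFZ15} reduced the pseudorandomness to one hypothesis. For progressions of length $k$, the sparse set should contain the expected number of copies of a certain linear configuration with $k2^{k-1}$ points, and of each of its subconfigurations. How little pseudorandomness one really needs remains a central question in the area; see the survey~\cite{Con26}.

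The exponential comes from the Cauchy--Schwarz inequality. Each application doubles the configuration, and the process ends at the cube which defines the Gowers norm~\cite{Gow01},
\[
\norm{f}_{U^s}^{2^s}=\EE\Bigl[\prod_{\omega\in\{0,1\}^s}f(x+\omega\cdot h)\Bigm| x\in\ZZ_N,\ h\in\ZZ_N^s\Bigr].
\]
This is why the relative Szemer\'edi theorem only reaches density $N^{-c_k}$ with $c_k$ exponentially small, although the threshold for random sets is $N^{-1/(k-1)}$~\cite{CG16,Sch16}. It is also why the narrowest known progressions of primes up to $X$ have common difference $(\log X)^{k2^{k-3}+\e}$, a recent result of Shao~\cite{Shao26} improving~\cite{TZ15,Shao17}, when the expected exponent for dense sets of primes is $k-1$.

In some settings the cube cannot be beaten. If $Q$ is a random polynomial of degree less than $s$ on $\mathbb{F}_2^n$, then $(-1)^Q$ has $U^s$-norm $1$, while any $2^s-1$ of its values are independent. The same is true of a product of random signs attached to the $(s-1)$-dimensional projections of $[N]^s$, so the octahedron is optimal for $s$-uniform hypergraphs. In $\ZZ_N$ with $N$ prime, random polynomials show only that $s+1$ points are needed. Our main result is that the truth is much closer to this lower bound than to $2^s$.

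\begin{theorem}[Forcing theorem]\label{thm:forcing}
For every $s\ge2$, there is a set $T\subset\ZZ^m$ with $|T|\le\exp(O(\log^3s))$ and $m=O(\log^2s)$ with the following property. For every $\e>0$, there is $\delta>0$ such that if $N$ is a sufficiently large prime and $f\colon\ZZ_N\to[-1,1]$ satisfies $\norm f_{U^s}\ge\e$, then
\[
\EE\Bigl[\prod_{u\in T}f(x+u\cdot h)\Bigm| x\in\ZZ_N,\ h\in\ZZ_N^m\Bigr]\ge\delta .
\]
Moreover, this average is nonnegative for every real $f$.
\end{theorem}

For example, a random $\pm1$-valued function with unbiased $K$-wise independent values has $\norm f_{U^s}=o(1)$ with high probability for $s$ up to $\exp(c(\log K)^{1/3})$. Counting cubes gives this only for $s\le\log_2K$. Theorem~\ref{thm:forcing} belongs to the theory of quasirandom sets begun by Chung and Graham~\cite{CG92}. The closest work we know is the study of norming systems of equations by Cho, Conlon, Lee, Skokan and Versteegen~\cite{CCLSV}, although we do not claim that our average defines a norm.

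Our second result needs no boundedness. It says that if a measure $\nu$ has the expected counts for configurations of at most $\exp(O(\sqrt d\log d))$ points, then $\nu-1$ is asymptotically orthogonal to all nilsequences of degree $d$. The number of points does not depend on the nilmanifold. This applies to sets so sparse that degenerate cubes make $\norm{\nu-1}_{U^{d+1}}$ tend to infinity.

A transference argument consists of a dense model theorem and a counting lemma. The second result gives a dense model theorem, with nilsequences as test functions, from subexponentially many forms. We fall short of doing the same for the counting lemma. Our relative Szemer\'edi theorem needs only one quasi-polynomial count of $\nu$, but it assumes that $\nu$ is at most a constant multiple of some fully pseudorandom measure. In particular, we do not improve the exponent for narrow progressions of primes.

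Here is the idea of the proofs. Suppose that $f$ correlates with a polynomial phase of degree $d$, so that $f=g\,e^{2\pi iQ}$, where $g$ has nonzero mean. Multiplying shifts of the phase along a solution to the Prouhet--Tarry--Escott problem lowers its degree by $t$, and such solutions can have far fewer than $2^t$ points. A similar economy underlies Vinogradov's improvement on Weyl differencing. The difficulty is that $g$ is arbitrary. Without Cauchy--Schwarz there is no positivity, and the shifts of $g$ may cancel the signal, much as in Gowers's uniform set with too few $4$-term progressions~\cite{Gow20}. We therefore use solutions which also have \emph{low complexity}, so that they see only the part of $g$ of degree less than $4t$. Szemer\'edi's theorem shows that the product of the shifts of this part is not negligible, even if its mean is zero. The product of the shifts of $f$ then has structure of degree at most $\max(d-t,4t)$. Taking $t\approx d/5$, we reach degree zero in $O(\log d)$ steps.

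Section~\ref{sec:results} contains the precise statements. We deduce the relative Szemer\'edi theorem from Theorem~\ref{thm:forcing} in Section~\ref{sec:rel}. In Section~\ref{sec:forcing}, we derive both forcing theorems from a construction of patterns and a reduction lemma, which are proved in Sections~\ref{sec:patterns} and~\ref{sec:reduction}. Section~\ref{sec:remarks} collects some open problems.

\section{Definitions and results}\label{sec:results}

\subsection*{Notation}
Throughout, $N$ is a prime tending to infinity, and functions on $\ZZ_N$ may depend on $N$. Other data, such as patterns, nilmanifolds and the constants $K$ and $\e$, are fixed. Terms $o(1)$ tend to zero with $N$. A \emph{measure} is a nonnegative function on $\ZZ_N$. For complex functions, the Gowers norms are defined with the usual conjugations, and $\norm f_{U^1}=|\EE f|$.

\subsection{Linear forms conditions}
A \emph{pattern} is a finite nonempty set $T\subset\ZZ^m$, for some $m$. We write
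\[
\Lambda_T(f)=\EE\Bigl[\prod_{u\in T}f(x+u\cdot h)\Bigm| x\in\ZZ_N,\ h\in\ZZ_N^m\Bigr].
\]

\begin{definition}[Linear forms condition]
A measure $\nu$ satisfies the \emph{linear forms condition of order $M$} if $\Lambda_T(\nu)=1+o(1)$ for every fixed pattern $T$ with $|T|\le M$.
\end{definition}

Expanding products, we see that $(\nu+1)/2$ then satisfies the same condition and that $\Lambda_T(\nu-1)=o(1)$ whenever $|T|\le M$.

The \emph{$k$-linear forms condition} of~\cite{CFZ15} concerns the $k2^{k-1}$ forms
\begin{equation}\label{eq:cfz}
\psi_{j,\omega}=\sum_{i\ne j}(i-j)x_i^{(\omega_i)},\qquad j\in[k],\ \omega\in\{0,1\}^{[k]\setminus\{j\}}.
\end{equation}
It asks that the product of $\nu(\psi_{j,\omega})$ over any subfamily have average $1+o(1)$. Let $c(k,\alpha)>0$ be the constant in the weighted Szemer\'edi theorem, so that $\Lambda_{\{0,\dots,k-1\}}(f)\ge c(k,\alpha)-o(1)$ whenever $0\le f\le1$ and $\EE f\ge\alpha$.

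\begin{theorem}[Relative Szemer\'edi theorem from one count]\label{thm:rel}
For every $k\ge3$, there are a pattern $T$ with $|T|\le\exp(O(\log^3k))$ and an integer $M$ such that the following holds. Let $\mu$ satisfy the linear forms condition of order $M$ and let $0\le\nu\le K\mu$. If $\Lambda_T(\nu-1)=o(1)$, then $\nu$ satisfies the $k$-linear forms condition. Consequently, if $0\le f\le\nu$ and $\EE f\ge\alpha$, then
\[
\EE[f(x)f(x+y)\cdots f(x+(k-1)y)\mid x,y\in\ZZ_N]\ge c(k,\alpha)-o(1).
\]
\end{theorem}

The majorant $\mu$ alone would give the lower bound $K^kc(k,\alpha/K)-o(1)$. The single count removes the dependence of the main term on $K$.

\subsection{Nilsequences}
A \emph{filtered nilmanifold of degree $d$} consists of the following data: a connected, simply connected nilpotent Lie group $G$; closed connected subgroups $G=G_0=G_1\supseteq\dots\supseteq G_{d+1}=\{1\}$ with $[G_i,G_j]\subseteq G_{i+j}$, where $G_i$ is trivial for $i>d$; and a discrete subgroup $\Gamma$ such that each $\Gamma\cap G_i$ is cocompact in $G_i$. For $q\colon\ZZ^m\to G$, put $\partial_vq(u)=q(u+v)q(u)^{-1}$. We call $q$ \emph{polynomial} if, for every $j$, all its $j$-fold derivatives take values in $G_j$.

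\begin{definition}[Tests]
A \emph{test} $\tau$ of degree $d$ is a filtered nilmanifold $G/\Gamma$ of degree $d$ together with a set $\mathcal F$ of continuous functions $G/\Gamma\to\CC$ which is compact in the uniform norm. Identify $\ZZ_N$ with $\{0,\dots,N-1\}$. A \emph{$\tau$-nilsequence} is a function $n\mapsto1_I(n)F(q(n)\Gamma)$, where $I\subseteq\{0,\dots,N-1\}$ is a possibly empty interval, $F\in\mathcal F$, and $q\colon\ZZ\to G$ is polynomial. We write $\norm f_\tau$ for the supremum of $|\EE f\chi|$ over all $\tau$-nilsequences $\chi$.
\end{definition}

Given finitely many tests of degree at most $d$, the product nilmanifold carries a test of degree $d$ which includes all their nilsequences. In the same way, products of a bounded number of their nilsequences belong to a single test of degree $d$. Nilsequences of degree $0$ are bounded multiples of indicators of intervals.

\begin{theorem}[Sparse forcing theorem]\label{thm:sparse}
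For every $d\ge2$, there is $M\le\exp(O(\sqrt d\log d))$ such that the following holds. If $\nu$ satisfies the linear forms condition of order $M$ and $\tau$ is any test of degree $d$, then $\norm{\nu-1}_\tau=o(1)$. Moreover, for every $f$ with $0\le f\le\nu$, there is $\tilde f\colon\ZZ_N\to[0,1]$ with $\norm{f-\tilde f}_\tau=o(1)$.
\end{theorem}

\begin{example}
Let $S\subseteq\ZZ_N$ contain each element with probability $p$, these events being $2M$-wise independent, and let $\nu=p^{-1}1_S$. A second moment calculation shows that Theorem~\ref{thm:sparse} applies with high probability when $p\ge N^{-1/(2M)}$. On the other hand, $\norm f_{U^{d+1}}^{2^{d+1}}\ge N^{-d}(\EE f^{2^d})^2$ for real $f$. So for large $d$ and $p=N^{-1/(2M)}$, the norm $\norm{\nu-1}_{U^{d+1}}$ tends to infinity.
\end{example}

\subsection{Balanced patterns and the reduction lemma}

\begin{definition}
A pattern $P\subset\ZZ^m$ is \emph{$t$-balanced} if it contains $0$, generates $\ZZ^m$, and comes with a partition $P=P^+\cup P^-$ such that
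\[
\sum_{u\in P^+}Q(u)=\sum_{u\in P^-}Q(u)
\]
for every real polynomial $Q$ of degree less than $t$. A pattern $P$ is \emph{$D$-coverable} if, for every $u\in P$, there are $D$ affine functions with integer coefficients whose product vanishes on $P\setminus\{u\}$ but not at $u$.
\end{definition}

Thus a $D$-coverable pattern has complexity at most $D-1$ in the sense of~\cite{GT10}. The product of a $D$-coverable and a $D'$-coverable pattern is $(D+D')$-coverable. The cube $\{0,1\}^t$ is $t$-balanced and $t$-coverable. By giving up a constant factor in the second property, we can make the pattern much smaller.

\begin{lemma}[Small balanced patterns]\label{lem:patterns}
For every $t\ge1$, there is a $t$-balanced, $4t$-coverable pattern $P\subset\ZZ^m$ with $m=O(\log 2t)$ and $|P|\le\exp(O(\log^22t))$.
\end{lemma}

For $h\in\ZZ_N^m$, define
\[
\Delta_{P,h}f(x)=\prod_{u\in P^+}f(x+u\cdot h)\prod_{u\in P^-}\overline{f(x+u\cdot h)}.
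\]
When $f$ is real the partition plays no role, and we use this notation for any pattern. The next lemma is the main step in the paper.

\begin{lemma}[Reduction lemma]\label{lem:reduction}
Let $1\le t\le D\le r+1$ and let $P\subset\ZZ^m$ be $t$-balanced and $D$-coverable. For every test $\tau$ of degree $r+t$ and all $K,\e>0$, there are a test $\tau'$ of degree $r$ and $\e'>0$ such that the following holds. Suppose that $\mu$ satisfies the linear forms condition of order $16^D|P|$, that $|f|\le K\mu$, and that $\norm f_\tau\ge\e$. Then, for $N$ sufficiently large, $\norm{\Delta_{P,h}f}_{\tau'}\ge\e'$ for at least $\e'N^m$ values of $h\in\ZZ_N^m$.
\end{lemma}

\subsection{Transference tools}
We quote two results. Both go back to Green and Tao~\cite[Section~10]{GT10}, and the second rests on the inverse theorem of Green, Tao and Ziegler~\cite{GTZ12}. Dodos and Kanellopoulos~\cite{DK22} proved them assuming only that $\norm{\mu-1}_{U^{2D}}=o(1)$, which follows from the hypothesis below.

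\begin{theorem}\label{thm:quoted}
Let $\mu$ satisfy the linear forms condition of order $4^D$ and let $f\colon\ZZ_N\to\CC$ satisfy $|f|\le K\mu$.
\begin{enumerate}
\item[(a)] There is $\tilde f$ with $|\tilde f|\le4K$ and $\norm{f-\tilde f}_{U^D}=o(1)$.
\item[(b)] If $\norm f_{U^D}\ge\e$ and $N$ is sufficiently large, then $\norm f_\tau\ge\delta$, where the test $\tau$ of degree $D-1$ and the constant $\delta>0$ depend only on $D$, $K$ and $\e$.
\end{enumerate}
\end{theorem}

To pass from the usual formulations to these, split $f$ into four nonnegative parts and, for (b), split $\ZZ_N$ into a bounded number of short intervals. The case $D=1$ is trivial.

We also need the generalized von Neumann theorem~\cite[Proposition~7.1]{GT10}. We recall the argument in order to count the forms that it uses.

\begin{lemma}\label{lem:vn}
Let $T$ be $D$-coverable, let $\mu$ satisfy the linear forms condition of order $2^D|T|$, and let $|f_u|\le K\mu$ for $u\in T$. If $\norm{f_v}_{U^D}=o(1)$ for some $v\in T$, then
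\[
\EE_{x,h}\prod_{u\in T}f_u(x+u\cdot h)=o(1).
\]
If $|f_u|\le1$ for all $u$ and $N$ is large, then this average is at most $\min_v\norm{f_v}_{U^D}$ in absolute value.
\end{lemma}

\begin{proof}
Let $\lambda_1,\dots,\lambda_D$ be the affine functions associated with $v$. Shifting $(x,h)$, we may replace $x+u\cdot h$ by $\psi_u(y)=x+u\cdot h+\sum_i\lambda_i(u)y_i$ and average over $y$. The form $\psi_v$ involves every $y_i$, while each other form omits one. Apply the Cauchy--Schwarz inequality in $y_1,\dots,y_D$ in turn. At step $i$, bound the factors not involving $y_i$ by $K\mu$ and keep them as a weight. This bounds the $2^D$th power of the absolute value of the average by a constant times
\[
\EE\Bigl[W\prod_{\omega\in\{0,1\}^D}\mathcal C^{|\omega|}f_v(\psi_v(y^{(\omega)}))\Bigr].
\]
Here $\mathcal C$ is conjugation and $W$ is the product of $\mu$ over the distinct forms $\psi_u(y^{(\omega)})$ with $u\ne v$, of which there are at most $2^{D-1}(|T|-1)$. Let $W'$ be the average of $W$ over $h$, with $x+v\cdot h$, $y^{(0)}$ and $y^{(1)}$ fixed. Expanding the square gives counts of patterns with at most $2^D|T|$ points, so
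\[
\EE\Bigl[(W'-1)^2\prod_\omega\mu(\psi_v(y^{(\omega)}))\Bigr]=o(1).
\]
By Cauchy--Schwarz once more, we may replace $W$ by $1$ with error $o(1)$, which leaves $\norm{f_v}_{U^D}^{2^D}$. When $\mu=K=1$, the constant is $1$ and there is no error.
\end{proof}

\begin{lemma}\label{lem:shifts}
Let $P\subset\ZZ^m$ be a pattern and let $\mu$ satisfy the linear forms condition of order $2M|P|$. There is $\mathcal H\subseteq\ZZ_N^m$ of density $1-o(1)$ such that $\Delta_{P,h}\mu$ satisfies the linear forms condition of order $M$, uniformly for $h\in\mathcal H$.
\end{lemma}

\begin{proof}
For $|T|\le M$, let $T'=\{(u,0,0):u\in T\}\cup\{(0,u,1):u\in T\}$, so that $\Lambda_{T'}=\Lambda_T^2$. As a function of $h$, the quantity $\Lambda_T(\Delta_{P,h}\mu)$ has mean $\Lambda_{P\times T}(\mu)=1+o(1)$ and second moment $\Lambda_{P\times T'}(\mu)=1+o(1)$. Apply Chebyshev's inequality and diagonalize over the countably many $T$.
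\end{proof}

\section{The relative Szemer\'edi theorem}\label{sec:rel}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Take $T$ from Theorem~\ref{thm:forcing} with $s=k-1$. Every pattern is coverable by one affine function per point, so $T$ is $D$-coverable for some $D\ge k$. Let $M$ be large in terms of $D$, $|T|$ and $k$. All the functions below are bounded by a constant multiple of $(\mu+1)/2$.

Theorem~\ref{thm:quoted}(a) gives a bounded function $w$, which we may take to be real, with $\norm{\nu-1-w}_{U^D}=o(1)$. Replacing $\nu-1$ by $w$ one factor at a time and using Lemma~\ref{lem:vn}, we find that $\Lambda_T(w)=\Lambda_T(\nu-1)+o(1)=o(1)$. By Theorem~\ref{thm:forcing}, $\norm w_{U^{k-1}}=o(1)$. Since the Gowers norms increase with the order, $\norm{\nu-1}_{U^{k-1}}=o(1)$.

Let $S\subset\ZZ^{2k}$ be the set of coefficient vectors of the forms~\eqref{eq:cfz}. Subtracting $x$ from $x_1^{(0)},x_1^{(1)}$ and adding $x$ to $x_2^{(0)},x_2^{(1)}$ adds $x$ to every form. The averages in the $k$-linear forms condition are therefore the numbers $\Lambda_{S'}(\nu)$ with $S'\subseteq S$. The pattern $S$ is $(k-1)$-coverable by coordinate functions, because $\psi_{j,\omega}$ is the only form involving all the variables $x_i^{(\omega_i)}$ with $i\ne j$. Lemma~\ref{lem:vn} now lets us replace each factor $\nu$ by $1$, so $\Lambda_{S'}(\nu)=1+o(1)$.

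The final assertion is the relative Szemer\'edi theorem of~\cite{CFZ15}, with the constant obtained by Zhao~\cite{Zhao14}.
\end{proof}

\section{The forcing theorems}\label{sec:forcing}

Both theorems follow by iterating the reduction lemma, with different step sizes.

\begin{proposition}\label{prop:iterate}
Let $d=d_0>d_1>\dots>d_n=0$ and $t_i=d_{i-1}-d_i$. For each $i$, let $P_i$ be $t_i$-balanced and $D_i$-coverable, where $t_i\le D_i\le d_i+1$. Put
\[
T=P_1\times\dots\times P_n\times\{0,1\}^2,\qquad D=\max_iD_i .
\]
For every test $\tau$ of degree $d$ and all $K,\e>0$, there is $\delta>0$ such that the following holds. If $\mu$ satisfies the linear forms condition of order $16^D|T|$, and $f$ is real with $|f|\le K\mu$ and $\norm f_\tau\ge\e$, then $\Lambda_T(f)\ge\delta$ for $N$ sufficiently large.
\end{proposition}

\begin{proof}
Let $R_i=P_1\times\dots\times P_i$, with $R_0$ a single point. We show by induction that there are tests $\tau_i$ of degree $d_i$ and constants $\e_i>0$ such that $\norm{\Delta_{R_i,h}f}_{\tau_i}\ge\e_i$ for at least an $\e_i$-fraction of all $h$. The case $i=0$ is the hypothesis.

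Suppose that this holds for $i-1$. By Lemma~\ref{lem:shifts}, we may discard an $o(1)$-fraction of the $h$ so that $\Delta_{R_{i-1},h}\mu$ satisfies the linear forms condition of order $16^D|P_i|$, uniformly over the rest. Apply Lemma~\ref{lem:reduction} with the pattern $P_i$ to the function $\Delta_{R_{i-1},h}f$, which is bounded in absolute value by $K^{|R_{i-1}|}\Delta_{R_{i-1},h}\mu$. The resulting test and constant do not depend on $h$. The lower bound on $N$ is also uniform in $h$, since the lemma applies to every sequence of remaining values of $h$. As $\Delta_{P_i,h'}\Delta_{R_{i-1},h}f=\Delta_{R_i,(h,h')}f$, this completes the induction.

The Fourier coefficients of the indicator of an interval have bounded $\ell^{4/3}$-norm. Hence H\"older's inequality gives $\norm g_{\tau_n}=O(\norm g_{U^2})$ for every $g$. The proposition now follows from the identity
\begin{equation}\label{eq:positive}
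\Lambda_T(f)=\EE_h\norm{\Delta_{R_n,h}f}_{U^2}^4 .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forcing}]
Start with $d_0=s-1$. While $d_{i-1}\ge5$, take $t_i=\lfloor d_{i-1}/5\rfloor$ and $D_i=4t_i\le d_i$, and let $P_i$ be given by Lemma~\ref{lem:patterns}. Finish with at most four steps in which $t_i=D_i=1$ and $P_i=\{0,1\}$. There are $O(\log s)$ steps in all, so $T$ has the required size and dimension. Nonnegativity follows from~\eqref{eq:positive}.

If $|f|\le1$ and $\norm f_{U^s}\ge\e$, then Theorem~\ref{thm:quoted}(b) gives $\norm f_\tau\ge\e'$, where the test $\tau$ of degree $s-1$ and $\e'>0$ depend only on $s$ and $\e$. Apply Proposition~\ref{prop:iterate} with $\mu=1$.
\end{proof}

For unbounded measures we must also pay the factor $16^D$. It is paid only once, not at every step, so it is worth taking steps of intermediate size.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
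Let $t=\lceil\sqrt d\log d\rceil$ and $d_0=d$. While $d_{i-1}\ge5t$, take $t_i=t$ and $D_i=4t$, and let $P_i$ be given by Lemma~\ref{lem:patterns}. Finish with fewer than $5t$ steps using $\{0,1\}$. Put $M=16^{4t}|T|$. Then
\[
\log M=O\bigl(t+(d/t)\log^22t\bigr)=O(\sqrt d\log d).
\]
Suppose that $\norm{\nu-1}_\tau\ge\e$ for infinitely many $N$. Proposition~\ref{prop:iterate}, with $f=\nu-1$, $\mu=(\nu+1)/2$ and $K=2$, gives $\Lambda_T(\nu-1)\ge\delta$ for infinitely many $N$. This contradicts the linear forms condition.

For the last assertion, we use the dense model theorem~\cite{Gow10,RTTV08}. It states that for every $\e>0$ there are $J$ and $\eta>0$ with the following property. Suppose that $\mathcal G$ is a family of $[-1,1]$-valued functions and $|\EE(\nu-1)\phi|\le\eta$ for every product $\phi$ of at most $J$ members of $\mathcal G$, including the empty product. Then, for every $0\le f\le\nu$, there is $0\le\tilde f\le1$ with $|\EE(f-\tilde f)\phi|\le\e$ for all $\phi\in\mathcal G$. Take $\mathcal G$ to consist of the real and imaginary parts of the $\tau$-nilsequences, scaled by a constant. The products in question belong to a single test of degree $d$, so the hypothesis holds for large $N$. Finally, let $\e$ tend to zero slowly.
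\end{proof}

\section{Small balanced patterns}\label{sec:patterns}

We use the classical pigeonhole argument for the Prouhet--Tarry--Escott problem~\cite{Wri35}; see~\cite{AL15} for a related multidimensional construction. Working in a simplex of logarithmic dimension keeps the complexity linear in $t$.

\begin{proof}[Proof of Lemma~\ref{lem:patterns}]
For bounded $t$, take the cube. For large $t$, let $m=\lceil3\log_2t\rceil$ and
\[
\Sigma=\{u\in\ZZ_{\ge0}^m:|u|\le4t\},\qquad|u|=u_1+\dots+u_m .
\]
Fix $u\in\Sigma$. Every other $v\in\Sigma$ has either $v_i<u_i$ for some $i$ or $|v|>|u|$. So $v$ is a zero of
\[
\prod_{i=1}^m\prod_{j=0}^{u_i-1}(v_i-j)\prod_{j=|u|+1}^{4t}(|v|-j),
\]
a product of $4t$ affine functions which does not vanish at $u$. Thus every subset of $\Sigma$ is $4t$-coverable.

To each $X\subseteq\Sigma$, associate the moments $\sum_{u\in X}u^\alpha$ with $|\alpha|<t$. There are at most $B=\binom{t+m}m$ of them. Each is an integer between $0$ and $(4t+1)^{m+t}<2^{t^2}$, so there are at most $2^{t^2B}$ possible lists. Since $m\le2t$,
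\[
|\Sigma|=B\prod_{i=1}^m\frac{4t+i}{t+i}\ge2^mB>t^2B .
\]
Hence two distinct sets $X,Y\subseteq\Sigma$ have the same moments. Take $P^+=X\setminus Y$ and $P^-=Y\setminus X$. Translate $P$ so that it contains $0$, and replace $\ZZ^m$ by the subgroup that $P$ generates. These operations preserve the moment identities and coverability, and $|P|\le(4t+1)^m$.
\end{proof}

\section{The reduction lemma}\label{sec:reduction}

The proof has three parts.
\begin{enumerate}
\item We split a nilsequence into pieces $\chi$ for which $\Delta_{P,h}$ lowers the degree by $t$. This uses that $P$ is balanced.
\item We show that if $g$ has nonzero mean, then $\Delta_{P,h}g$ is often not $U^D$-uniform. This uses that $P$ is coverable.
\item We apply the second part to $g=f\chi$.
\end{enumerate}

\subsection{Differencing nilsequences}
Ordinary differencing lowers the degree of a nilsequence which transforms by a character of the last subgroup in the filtration~\cite{GT12}. We need to use the last $t$ subgroups at once. They are contained in an abelian group which need not be central, so characters make sense only locally.

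\begin{lemma}\label{lem:nil}
Let $1\le t\le r+1$, let $P\subset\ZZ^m$ be $t$-balanced, let $\tau$ be a test of degree $r+t$, and let $\e>0$. There are a constant $B$ and a test $\tau^*$ of degree $r$ such that the following holds. Every $\tau$-nilsequence is uniformly within $\e$ of a linear combination, with at most $B$ terms and coefficients of modulus at most $B$, of functions $\chi$ such that $|\chi|\le1$ and $\Delta_{P,h}\chi$ is a $\tau^*$-nilsequence for every $h\in\ZZ_N^m$.
\end{lemma}

Let $G/\Gamma$ be the nilmanifold of $\tau$. For $i\ge0$, let $\bG_i$ be the set of maps $\ZZ^m\to G$ whose $j$-fold derivatives take values in $G_{i+j}$ for all $j\ge0$. Let $\bGa$ be the set of $\Gamma$-valued members of $\bG_0$. We use some standard facts about polynomial maps; see~\cite{Lei02}, \cite[Section~6]{GT12} and~\cite[Appendix~B]{GTZ12}. The $\bG_i$ are groups under pointwise multiplication, and $[\bG_i,\bG_j]\subseteq\bG_{i+j}$. The members of $\bG_i$ are exactly the maps
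\begin{equation}\label{eq:taylor}
q(u)=\prod_\alpha q_\alpha^{\binom u\alpha},\qquad q_\alpha\in G_{i+|\alpha|},
\end{equation}
where the product is taken in a fixed order of increasing $|\alpha|$. The coefficients are unique, and $q\in\bGa$ if and only if they all lie in $\Gamma$. Consequently, $\bG_i$ is a connected, simply connected nilpotent Lie group in which $\bGa\cap\bG_i$ is discrete and cocompact. Fix a compact set $\Omega$ with $\bG_0=\Omega\bGa$.

Let $A=G_{r+1}$. This is a normal subgroup, and it is abelian because $2(r+1)>r+t$. Let $\pi\colon G\to G/A$ be the projection. The subgroup $\pi(\Gamma)$ is discrete. The following observation says that there are no carries in a small neighbourhood.

\begin{lemma}\label{lem:carry}
There is a neighbourhood $U$ of the identity in $G/A$ with the following property. If $q\in\bG_0$ and $w\colon P\to U$ satisfy $\pi(q(u))\in w(u)\pi(\Gamma)$ for all $u\in P$, then $w=\pi\circ q'$ on $P$ for some $q'\in\bG_0$.
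\end{lemma}

\begin{proof}
Let $\rho\colon\bG_0\to(G/A)^P$ be the homomorphism $q\mapsto(\pi(q(u)))_{u\in P}$. Then $w\in\rho(\Omega)\gamma$ for some $\gamma\in\pi(\Gamma)^P$. The compact sets $\rho(\Omega)\gamma$ form a locally finite family. For small $U$, the set $U^P$ therefore meets only those which contain the identity. For these, $\gamma\in\rho(\bG_0)$, and hence $w\in\rho(\bG_0)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nil}]
\emph{The decomposition.} Take $U$ as in Lemma~\ref{lem:carry}, open and so small that $U^{-1}U\cap\pi(\Gamma)$ is trivial and $\pi$ has a continuous section $\sigma\colon U\to G$. For each $c\in G$, the map $(w,a)\mapsto c\sigma(w)a\Gamma$ identifies $U\times A/(\Gamma\cap A)$ with an open subset of $G/\Gamma$. Call a function on $G/\Gamma$ a \emph{local character} if it vanishes outside such a set and is given on it by
\[
F(c\sigma(w)a\Gamma)=\phi(w)\xi(a),
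\]
where $\phi\colon U\to[0,1]$ is continuous with compact support and $\xi$ is a character of the torus $A/(\Gamma\cap A)$. By a partition of unity and the Stone--Weierstrass theorem, local characters span a dense subspace of $C(G/\Gamma)$. By compactness, finitely many of them approximate every function in the test to within $\e$, with bounded coefficients. We may also cut intervals into boundedly many pieces. It thus suffices to treat
\[
\chi(n)=1_I(n)F(p(n)\Gamma),
\]
where $F$ is a fixed local character, $p\colon\ZZ\to G$ is polynomial, and $|I|\le\theta N$ for a small constant $\theta=\theta(P)<1/2$.

\emph{An invariance property.} Define a continuous function on $\bG_0$ by
\[
\bF(q)=\prod_{u\in P^+}F(q(u)\Gamma)\prod_{u\in P^-}\overline{F(q(u)\Gamma)} .
\]
It is invariant under right multiplication by $\bGa$. We claim that
\begin{equation}\label{eq:invariant}
\bF(bq)=\bF(q)\qquad\text{for all }b\in\bG_{r+1}\text{ and }q\in\bG_0 .
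\end{equation}
Since $b$ takes values in $A$ and $|F|$ is $A$-invariant, we may assume that $\bF(q)\ne0$. Then $q(u)\Gamma=c\sigma(w(u))a(u)\Gamma$ for each $u\in P$, with $w(u)\in U$ and $a(u)\in A$. Lemma~\ref{lem:carry}, applied to $c^{-1}q$, gives $q'\in\bG_0$ with $\sigma(w(u))\in q'(u)A$ for all $u\in P$. Put $b'=(cq')^{-1}b(cq')$, which lies in $\bG_{r+1}$. As $A$ is abelian,
\[
b(u)\,c\sigma(w(u))a(u)=c\sigma(w(u))\,b'(u)a(u),
\]
so $F(b(u)q(u)\Gamma)=\xi(b'(u))F(q(u)\Gamma)$ for $u\in P$. The group $G_{r+1+t}$ is trivial, so~\eqref{eq:taylor} shows that $\xi(b'(u))=e^{2\pi iQ(u)}$ for a real polynomial $Q$ of degree less than $t$. These factors cancel because $P$ is $t$-balanced, which proves~\eqref{eq:invariant}.

The quotient $\bG_1/\bG_{r+1}$, with the images of $\bG_1,\bG_2,\dots$ and of $\bGa\cap\bG_1$, defines a filtered nilmanifold of degree $r$. By~\eqref{eq:invariant} and the normality of $\bG_{r+1}$, the functions $q\mapsto\bF(\kappa q)$ with $\kappa\in\Omega$ descend to a compact family of continuous functions on it. Let $\tau^*$ be this test.

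\emph{Computing the difference.} Fix $h$. Suppose that, for some $x$, all the residues $x+u\cdot h$ with $u\in P$ have representatives $n_u\in I$. (Otherwise $\Delta_{P,h}\chi=0$.) The numbers $(n_u-n_0)/N$ have absolute value at most $\theta$ and agree modulo $1$ with a linear function of $u$. The argument of Lemma~\ref{lem:carry}, applied to affine maps into $\RR$ modulo $\ZZ$, shows that for small $\theta$ they are the values of a real affine function. Thus $n_u-n_0=\lambda(u)$ with $\lambda$ linear, and $\lambda$ is integer-valued on $\ZZ^m$ because $P$ generates $\ZZ^m$. Moreover, $\lambda$ depends only on $h$, since for $u\in P$ the number $\lambda(u)$ is the residue of $u\cdot h$ of least absolute value. It follows that
\[
\Delta_{P,h}\chi(n)=1_{I'}(n)\bF(\bg(n)),\qquad I'=\bigcap_{u\in P}(I-\lambda(u)),
\]
where $\bg(n)\in\bG_0$ is the map $u\mapsto p(n+\lambda(u))$.

The $j$-fold derivatives of $n\mapsto\bg(n)$ take values in $\bG_j$. Write $\bg(0)=\kappa\gamma$ with $\kappa\in\Omega$ and $\gamma\in\bGa$, and put $\bg'(n)=\kappa^{-1}\bg(n)\gamma^{-1}$. Then $\bg'(0)=1$, and the derivatives of $\bg'$ are conjugates of those of $\bg$. So $\bg'$ is a polynomial sequence in $\bG_1$. Since $\bF(\bg(n))=\bF(\kappa\bg'(n))$, the function $\Delta_{P,h}\chi$ is a $\tau^*$-nilsequence. We finish by combining the tests arising from the finitely many local characters.
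\end{proof}

\subsection{Nonvanishing}
The next lemma replaces the positivity of the Gowers norm. We multiply $g$ by the conjugate of its structured part, which makes that part nonnegative, and then use Szemer\'edi's theorem. The structured part is built by an iteration in the style of Trevisan, Tulsiani and Vadhan~\cite{TTV09}, using the closure of dual functions under products as in~\cite{GT08,Zhao14}.

\begin{lemma}\label{lem:nonvanishing}
Let $P=P^+\cup P^-\subset\ZZ^m$ be $D$-coverable. For every $\e>0$, there is $\delta>0$ such that, for large $N$, every $g\colon\ZZ_N\to\CC$ with $|g|\le1$ and $|\EE g|\ge\e$ satisfies $\EE_h\norm{\Delta_{P,h}g}_{U^D}\ge\delta$.
\end{lemma}

\begin{proof}
Let $\cK$ be the convex hull of the functions
\[
x\mapsto\EE\Bigl[\prod_{\omega\in\{0,1\}^D\setminus\{0\}}b_\omega(x+\omega\cdot y)\Bigm|y\in\ZZ_N^D\Bigr],\qquad|b_\omega|\le1 .
\]
It contains the constants of modulus at most $1$ and is closed under translation and conjugation. It is also closed under products: in a product of averages over $y$ and $y'$, substitute $y'=y+z$ and fix $z$. By the Gowers--Cauchy--Schwarz inequality, $|\EE f\bar\psi|\le\norm f_{U^D}$ for all $f$ and all $\psi\in\cK$. Conversely, if $|f|\le1$, then $\norm f_{U^D}^{2^D}=\EE f\bar\psi$ for some $\psi\in\cK$.

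Let $0<\eta\le\e/2$ be chosen later. We claim that there is $\phi\in B\cK$, where $B$ depends only on $\eta$, such that $|\phi|\le1$ and
\begin{equation}\label{eq:regular}
|\EE(g-\phi)\bar\psi|\le\eta\qquad\text{for all }\psi\in\cK\cup\phi\cK .
\end{equation}
Fix a polynomial $R$ in $z$ and $\bar z$ which maps the disc $|z|\le2$ into the unit disc and is within $\eta^2/10$ of the nearest-point projection there. Start with $\phi=0$. If~\eqref{eq:regular} fails for $\psi$, multiply $\psi$ by a phase so that the average is positive. Since $|\psi|\le1$,
\[
\EE|g-\phi-\eta\psi|^2\le\EE|g-\phi|^2-\eta^2 .
\]
Projection onto the unit disc does not increase the distance to $g$. So replacing $\phi$ by $R(\phi+\eta\psi)$ decreases $\EE|g-\phi|^2$ by at least $\eta^2/2$. The process stops after at most $2/\eta^2$ steps, and the closure properties of $\cK$ give the bound $B$. This proves the claim.

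Taking $\psi=1$ in~\eqref{eq:regular} gives $\EE|\phi|^2\ge\e^2/4$. A translate of $P$ lies in some box $\{0,\dots,L-1\}^m$. Applying the weighted Szemer\'edi theorem once for each coordinate of the box, and using $|\phi|\le1$, we obtain $\Lambda_P(|\phi|^2)\ge c$. Here $c>0$ depends only on $P$ and $\e$, and not on $\eta$.

Taking $\psi\in\phi\cK$ in~\eqref{eq:regular} gives $\norm{g\bar\phi-|\phi|^2}_{U^D}\le2\eta^{1/2^D}$. By Lemma~\ref{lem:vn} and telescoping,
\[
\bigl|\EE_{x,h}\Delta_{P,h}g(x)\overline{\Delta_{P,h}\phi(x)}\bigr|
=\bigl|\EE_{x,h}\Delta_{P,h}(g\bar\phi)(x)\bigr|
\ge c-2|P|\eta^{1/2^D}\ge c/2
\]
for a suitable $\eta$. Since $\Delta_{P,h}\phi\in B^{|P|}\cK$ for every $h$, the left-hand side is at most $B^{|P|}\EE_h\norm{\Delta_{P,h}g}_{U^D}$.
\end{proof}

\subsection{Reduction lemma proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Below, $c_1,c_2,\dots$ are positive constants depending only on $P$, $D$, $r$, $\tau$, $K$ and $\e$, and $N$ is sufficiently large. We have $\EE|f|\le2K$. Apply Lemma~\ref{lem:nil} with accuracy $\e/(4K)$. By the pigeonhole principle, there is $\chi$ with $|\chi|\le1$ and $|\EE f\chi|\ge c_1$ such that every $\Delta_{P,h}\chi$ is a $\tau^*$-nilsequence, where $\tau^*$ is a fixed test of degree $r$. Put $g=f\chi$, so that $|g|\le K\mu$.

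Since $\mu$ satisfies the linear forms condition of order $4^{2D}$, Theorem~\ref{thm:quoted}(a) gives $\tilde g$ with $|\tilde g|\le4K$ and $\norm{g-\tilde g}_{U^{2D}}=o(1)$. In particular, $|\EE\tilde g|\ge c_1/2$. The quantity $\EE_h\norm{\Delta_{P,h}g}_{U^D}^{2^D}$ is an average of copies of $g$ and $\bar g$ over the pattern $P\times\{0,1\}^D$, which is $2D$-coverable and has $2^D|P|$ points. Lemma~\ref{lem:vn} applies to it with the majorant $(\mu+1)/2$, as it requires only order $8^D|P|$. Together with Lemma~\ref{lem:nonvanishing} and H\"older's inequality, this gives
\begin{equation}\label{eq:average}
\EE_h\norm{\Delta_{P,h}g}_{U^D}^{2^D}=\EE_h\norm{\Delta_{P,h}\tilde g}_{U^D}^{2^D}+o(1)\ge c_2 .
\end{equation}

Write $\mu_h=\Delta_{P,h}\mu$, so that $|\Delta_{P,h}g|\le K^{|P|}\mu_h$. By Lemma~\ref{lem:shifts}, $\mu_h$ satisfies the linear forms condition of order $4^D$ uniformly on a set $\mathcal H$ of density $1-o(1)$. The quantity $\norm{\mu_h}_{U^D}^{2^D}$ is $1+o(1)$ on $\mathcal H$ and has mean $1+o(1)$ over all $h$. Hence the values $h\notin\mathcal H$ contribute $o(1)$ to the left-hand side of~\eqref{eq:average}, while the terms with $h\in\mathcal H$ are bounded. So there are at least $c_3N^m$ values $h\in\mathcal H$ with $\norm{\Delta_{P,h}g}_{U^D}\ge c_3$.

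For each such $h$, Theorem~\ref{thm:quoted}(b) gives a nilsequence $\psi_h$, belonging to a fixed test of degree $D-1\le r$, such that
\[
\bigl|\EE[\Delta_{P,h}f\cdot\Delta_{P,h}\chi\cdot\psi_h]\bigr|=\bigl|\EE[\Delta_{P,h}g\cdot\psi_h]\bigr|\ge c_4 .
\]
The products $\Delta_{P,h}\chi\cdot\psi_h$ all belong to one test $\tau'$ of degree $r$. The lemma follows with $\e'=\min(c_3,c_4)$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\noindent\textbf{The counting lemma.}
The main problem left open is whether the linear forms condition of order $2^{o(k)}$, or even of order $(2-c)^k$, implies the relative Szemer\'edi theorem with no auxiliary majorant. Our argument begins from a correlation with a nilsequence. We know how to extract such a correlation from an irregular count of progressions in a sparse set only through the generalized von Neumann theorem, which uses exponentially many forms.

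\medskip
\noindent\textbf{The smallest forcing pattern.}
The minimum size of a pattern as in Theorem~\ref{thm:forcing} lies between $s+1$ and $\exp(O(\log^3s))$. For the lower bound, take $f(x)=\cos(2\pi Q(x)/N)$, where $Q$ is a random polynomial over $\ZZ_N$ of degree less than $s$. Is the minimum polynomial in $s$? If there are $t$-balanced, $O(t)$-coverable patterns of polynomial size, then our proof gives $\exp(O(\log^2s))$. We note that our pattern is $4s$-coverable, so Theorem~\ref{thm:forcing} has the partial converse $\Lambda_T(f)\le\norm f_{U^{4s}}$ for $|f|\le1$.

\medskip
\noindent\textbf{Quantitative bounds.}
The cube gives $\delta=\e^{2^s}$ in Theorem~\ref{thm:forcing}. Our proof uses the inverse theorem and Szemer\'edi's theorem at every step, and we have not tracked the dependence of $\delta$ on $\e$. It would be interesting to know whether any pattern with $2^{o(s)}$ points admits a polynomial dependence.

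\end{document}
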